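\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[a4paper,margin=2.5cm]{geometry}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\pp}{\overline\partial}
\newcommand{\ddb}{\sqrt{-1}\partial\overline\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Fundamental groups of the regular loci of singular Einstein spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the orbifold fundamental group of a projective klt pair $(X,D)$ with $-(K_X+D)$ nef is virtually abelian. The same holds for the fundamental group of the regular locus of a compact K\"ahler klt space with vanishing first Chern class. In particular, this group is finite for irreducible Calabi--Yau and irreducible holomorphic symplectic varieties. We also prove the conjecture of Sun--Wang--Zhang that the regular locus of a noncollapsed limit with bounded Ricci curvature has finite local fundamental groups.
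\end{abstract}
\maketitle

\section{Introduction}

A lower Ricci bound restricts the fundamental group because it passes to the universal cover, where volume comparison applies. For a singular space, the finer invariant is the fundamental group of the regular locus. That locus is incomplete, and shortest paths in its universal cover might run into the singular set. The classical argument therefore breaks down, even when the space itself satisfies volume comparison.

In this paper we replace volume comparison by gradient estimates on arbitrary covers of the regular locus. We apply them to klt pairs and to limits of manifolds with bounded Ricci curvature.

Let $(X,D)$ be a klt pair, where $D=\sum d_jD_j$ is an effective $\Q$-divisor. Put $m_j=\lfloor 1/(1-d_j)\rfloor$ and let $\gamma_j$ be a meridian of $D_j$. The \emph{orbifold fundamental group} is
\[
\pi_1(X,D):=\pi_1(X_{\reg}\setminus\supp D)\big/\langle\!\langle\gamma_j^{m_j}\rangle\!\rangle .
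\]
It surjects onto $\pi_1(X_{\reg})$, and equals this group if $D=0$. It is conjectured to be virtually abelian whenever $-(K_X+D)$ is nef. This belongs to the circle of Campana's abelianity conjecture \cite{Cam11}; see \cite{GGK,Wan,GLM} for various forms of the question.

For smooth projective $X$ and $D=0$, the conjecture follows from work of Demailly--Peternell--Schneider \cite{DPS}, P\u aun \cite{Pau97} and Q.~Zhang \cite{Zha}. Liu \cite{Liu} obtained virtual nilpotency for compact K\"ahler orbifolds with nef anticanonical bundle, and surfaces are treated in \cite{CC14,GLM}. Braun \cite{Bra} proved finiteness when $-(K_X+D)$ is nef and big. When $K_X\equiv0$ and the augmented irregularity vanishes, Greb--Guenancia--Kebekus \cite{GGK} showed that every finite-dimensional complex representation of $\pi_1(X_{\reg})$ has finite image. To our knowledge, finiteness of the group itself was open. Our main result proves the conjecture.

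\begin{mainthm}\label{thm:A}
Let $(X,D)$ be a projective klt pair of dimension $n$ with $-(K_X+D)$ nef. Then $\pi_1(X,D)$ has a free abelian subgroup of finite index and of rank at most $2n$.
\end{mainthm}

For trivial first Chern class, projectivity is not needed. Recall that the augmented irregularity $\tilde q(X)$ is the supremum of $h^1(X',\mathcal O_{X'})$ over all quasi-\'etale covers $X'\to X$.

\begin{mainthm}\label{thm:B}
Let $X$ be a compact K\"ahler space with klt singularities and $c_1(X)=0$. Then:
\begin{enumerate}
\item $\pi_1(X_{\reg})$ is virtually abelian, and it is finite if $\tilde q(X)=0$;
\item $X$ has a quasi-\'etale cover which is the product of a complex torus with irreducible Calabi--Yau and irreducible holomorphic symplectic varieties whose regular loci are simply connected.
\end{enumerate}
\end{mainthm}

The second assertion adds to the singular Beauville--Bogomolov decomposition \cite{HP,BGL} the simple connectivity that the factors have in the smooth case.

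We next turn to the Riemannian setting. Let $\mathcal M(N,v)$ be the class of pointed Gromov--Hausdorff limits $(Z,z)$ of complete $N$-manifolds $(M_i,z_i)$ with $|\Ric|\le N-1$ and $\vol B(z_i,1)\ge v$. Write $\cR$ for the regular locus of $Z$. Sun--Wang--Zhang proved that the local first Betti number of $\cR$ vanishes, and conjectured that its local fundamental group is finite \cite[Conjecture~1]{SWZ}. We prove this with uniform constants.

\begin{mainthm}\label{thm:C}
There are $\delta=\delta(N,v)>0$ and $C=C(N,v)$ with the following property. For every $(Z,z)\in\mathcal M(N,v)$, $r\in(0,1]$ and $x\in B(z,\delta r)\cap\cR$, the image of
\[
\pi_1(B(z,\delta r)\cap\cR,x)\longrightarrow\pi_1(B(z,r)\cap\cR,x)
\]
has order at most $C$.
\end{mainthm}

The starting point is an idea that Hallgren--Zhang \cite[Section~3]{HZ} used to prove H\"ormander's estimate on singular K\"ahler--Ricci shrinkers. For a bundle-valued harmonic form, an improved Kato inequality makes a \emph{concave} power of the norm a subsolution. This power has enough integrability to absorb the errors from cutting off the singular set. Related removability arguments appear in \cite{LS,GS}.

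The rank of the bundle plays no role in this mechanism. We apply it to the flat Hilbert bundle with fibre $\ell^2(\Gamma)$, whose sections are the functions on a $\Gamma$-cover. All cut-offs are then made on the base, and no prior information about the cover is needed. For Theorem~\ref{thm:C}, a power slightly less than one suffices, as in \cite{HZ}. For a general singular K\"ahler--Einstein metric we do not have the required volume estimate near the singular set, and we use the logarithm instead.

On the base itself, gradient estimates for singular K\"ahler--Einstein metrics were obtained in \cite{Sze,GS} under additional hypotheses on a resolution. We use neither these results nor the finiteness theorems of \cite{Bra}.

\subsection*{Outline of Paper}
Section~\ref{sec:prelim} collects the facts we quote about K\"ahler--Einstein pairs and discrete groups.

In Section~\ref{sec:hessian}, we prove an $L^2$ Hessian estimate on covers of the smooth locus of a K\"ahler--Einstein pair. The two parts of the Hessian are controlled by two different approximation schemes. The logarithmic Kato argument shows that these schemes have the same limit.

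In Section~\ref{sec:heat}, we deduce a Li--Yau inequality and a packing bound on the cover. Theorems~\ref{thm:A} and~\ref{thm:B} follow in Section~\ref{sec:AB}.

Section~\ref{sec:C} proves Theorem~\ref{thm:C} and is independent of Sections~\ref{sec:prelim}--\ref{sec:AB}.

\subsection*{Conventions and Notation}
\begin{itemize}[leftmargin=*]
\item Varieties and covering spaces are connected. The Riemannian Laplacian is $\Delta$, and on a K\"ahler manifold $\Delta_\omega=\tr_\omega\ddb=\frac12\Delta$.
\item For a possibly incomplete Riemannian manifold, $W^{1,2}$ is the space of $L^2$ functions with $L^2$ gradient, and $W^{1,2}_0$ is the closure of $C_c^\infty$ in it. As an operator, $\Delta$ is the Friedrichs extension.
\item Let $\widetilde U\to U$ be a normal Riemannian covering with group $\Gamma$, and let $T$ be a tensor on $\widetilde U$. Its \emph{fibre norm} is the function on $U$ given by
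\[
|T|_\Gamma(x)=\Big(\sum_{\tilde x\mapsto x}|T|^2(\tilde x)\Big)^{1/2}.
\]
Thus $\int_{\widetilde U}|T|^2=\int_U|T|_\Gamma^2$. We do not distinguish objects on $U$ from their lifts.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{K\"ahler--Einstein pairs}\label{sec:KE}
We consider klt pairs $(X,D)$ of dimension $n$ in two settings:
\begin{enumerate}[label=(\Roman*)]
\item $X$ is projective and $K_X+D$ is ample;
\item $X$ is compact K\"ahler, $D=0$ and $K_X$ is trivial.
\end{enumerate}
Put $U=X_{\reg}\setminus\supp D$. By \cite{EGZ,Pau08}, there is a closed positive current $\omega$ on $X$ with bounded local potentials which is a smooth K\"ahler metric on $U$ and satisfies $\Ric(\omega)=-c\,\omega$ there. In setting (I), $c=1$ and $\omega\in2\pi c_1(K_X+D)$. In setting (II), $c=0$.

Choose a projective log resolution $\pi\colon Y\to X$ which is an isomorphism over the open set where both $X$ and $\supp D$ are smooth, and such that the preimage $E$ of the complement is a divisor. Every component of $E$ is $\pi$-exceptional. Let $F$ be the union of $E$ and the strict transform of $\supp D$, so that $U=Y\setminus F$.

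Fix a K\"ahler form $\kappa$ on $Y$. Let $s_i$ be defining sections of the components $F_i$ of $F$, with Hermitian norms $|s_i|<1$, and put
\[
\lambda=\sum_i\log|s_i|^2,\qquad \ddb\lambda=2\pi[F]-\Theta,
\]
where $\Theta$ is smooth. On $Y$ we have $\omega=\theta+\ddb\varphi$, where $\theta$ is the pullback of a K\"ahler form on $X$ and $\varphi$ is bounded.

\begin{lemma}\label{lem:metric}
The following hold.
\begin{enumerate}
\item There is a constant $C$ such that $\omega\ge C^{-1}e^{C\lambda}\kappa$ on $U$.
\item Near a point of $F\setminus E$ lying on $D_j=\{z=0\}$, the metric is uniformly equivalent, in local coordinates $(z,w)$, to $|z|^{-2d_j}|dz|^2+|dw|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The second assertion is the theorem of Guenancia--P\u aun on conic singularities over the log smooth locus \cite[Section~6]{GP}.

The first follows from the standard Laplacian estimate, which we recall. We have
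\[
\omega^n=e^{c\varphi+G}\prod_i|s_i|^{2a_i}\kappa^n=e^{\psi^+-\psi^-}\kappa^n .
\]
Here $G$ is smooth, $a_i>-1$, and $\psi^-=-\sum_{a_i<0}a_i\log|s_i|^2$, so that both $\psi^\pm$ are quasi-plurisubharmonic. Choose a nonnegative combination $\psi_E$ of the functions $\log|s_i|^2$ such that $\theta+\ddb\psi_E$ is a K\"ahler current. The proof of \cite[Theorem~B.1]{BBEGZ} applies the maximum principle, on smooth approximations, to $\log\tr_\kappa\omega+\psi^--A(\varphi-\psi_E)$ with $A$ large. It gives
\[
\tr_\kappa\omega\le Ce^{-A\psi_E-\psi^-}\le Ce^{-C\lambda}.
\]
Since also $\omega^n\ge C^{-1}e^{C\lambda}\kappa^n$, the lower bound follows.
\end{proof}

A normal covering $\widetilde U\to U$ with group $\Gamma$ is called \emph{admissible} if $\gamma_j^{m_j}=1$ in $\Gamma$ for every $j$. No condition is imposed along $E$.

\subsection{The generalized Margulis lemma}
We use the following theorem of Breuillard--Green--Tao.

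\begin{theorem}[{\cite[Corollary~11.17]{BGT}}]\label{thm:BGT}
For every $K$ there is $\epsilon(K)>0$ with the following property. Let $M$ be a metric space in which every ball of radius $4$ can be covered by $K$ balls of radius $1$. Let $\Gamma$ be a group of isometries such that $\{\gamma:\gamma x\in\Sigma\}$ is finite for every point $x$ and every bounded set $\Sigma$. Then, for every $x$, the group generated by $\{\gamma:d(x,\gamma x)<\epsilon(K)\}$ is virtually nilpotent.
\end{theorem}

\section{Hessian estimates on covers}\label{sec:hessian}

Throughout this section $(X,D,\omega)$ is as in Section~\ref{sec:KE}, and $\widetilde U\to U$ is an admissible covering with group $\Gamma$. Our goal is the following.

\begin{prop}\label{prop:hessian}
We have $W^{1,2}(\widetilde U)=W_0^{1,2}(\widetilde U)$. Moreover, every $h$ in the domain of $\Delta$ on $\widetilde U$ satisfies
\[
\|\nabla^2h\|_{L^2}\le C\big(\|h\|_{L^2}+\|\Delta h\|_{L^2}\big).
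\]
\end{prop}

\subsection{Cut-off functions}
Fix a smooth function $\chi\colon\mathbb R\to[0,1]$ which vanishes on $(-\infty,-2]$ and equals $1$ on $[-1,\infty)$. For large $t$, put $\chi_t=\chi(\lambda/t)\in C_c^\infty(U)$. Then
\begin{equation}\label{eq:cutoff}
|\Delta_\omega\chi_t|+|\partial\chi_t|^2\le C\Big(\frac{|\partial\lambda|_\omega^2}{t^2}+\frac{\tr_\omega\kappa}{t}\Big)\mathbf 1_{\{-2t\le\lambda\le-t\}}.
\end{equation}

\begin{lemma}\label{lem:cutoff}
For large $t$ we have $|\Delta_\omega\chi_t|\le e^{Ct}$. Furthermore, there is a finite measure $\sigma$ on $Y$ with $\sigma(E)=0$ such that, for every closed set $V\subset Y$,
\[
\limsup_{t\to\infty}\ t\int_{V\cap U}\big(|\Delta_\omega\chi_t|+|\partial\chi_t|^2\big)\omega^n\le C\sigma(V).
\]
\end{lemma}
\begin{proof}
The pointwise bound follows from \eqref{eq:cutoff}, Lemma~\ref{lem:metric}(1) and $|\partial\lambda|_\kappa^2\le Ce^{-\lambda}$.

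Choose a smooth convex function $g$ which is constant on $(-\infty,-3]$, equals the identity on $[-\frac12,\infty)$, and has $g''>0$ on $[-2,-1]$. Put $g_t(x)=tg(x/t)$. The functions $g_t(\lambda)$ are smooth on $Y$ and decrease to $\lambda$ as $t\to\infty$. Consider the positive measures
\[
\sigma_t:=g_t''(\lambda)\sqrt{-1}\partial\lambda\wedge\pp\lambda\wedge\omega^{n-1}
=\ddb g_t(\lambda)\wedge\omega^{n-1}+g_t'(\lambda)\,\Theta\wedge\omega^{n-1}.
\]
Since $\varphi$ is bounded, $\kappa\wedge\omega^{n-1}$ is a finite measure which does not charge $F$. By monotone convergence for Monge--Amp\`ere products \cite[Chapter~III, \S4]{Dem}, $\sigma_t$ converges weakly on $Y$ to
\[
\sigma:=2\pi[F]\wedge\omega^{n-1}=2\pi\sum_i(\theta+\ddb\varphi)|_{F_i}^{\,n-1}.
\]
If $F_i\subset E$, the $i$-th summand has total mass $\int_{F_i}\theta^{n-1}=0$, because $\dim\pi(F_i)\le n-2$. Otherwise it is the Monge--Amp\`ere measure of a bounded potential on $F_i$, and does not charge the pluripolar set $F_i\cap E$. Hence $\sigma(E)=0$.

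Finally, by \eqref{eq:cutoff}, the expression inside the $\limsup$ is at most
\[
C\sigma_t(V)+C\int_{\{\lambda\le-t\}\cap U}\kappa\wedge\omega^{n-1}.
\]
The last integral tends to zero, and $\limsup\sigma_t(V)\le\sigma(V)$.
\end{proof}

\begin{lemma}\label{lem:density}
We have $W^{1,2}(\widetilde U)=W_0^{1,2}(\widetilde U)$.
\end{lemma}
\begin{proof}
Let $u\in W^{1,2}(\widetilde U)$. Then $|u|_\Gamma\in W^{1,2}(U)$ and $|\nabla|u|_\Gamma|\le|\nabla u|_\Gamma$. Put $u_A=u\min\{1,A/|u|_\Gamma\}$. We have
\[
|\nabla(u_A-u)|_\Gamma\le2|\nabla u|_\Gamma\,\mathbf 1_{\{|u|_\Gamma>A\}},
\]
so $u_A\to u$ in $W^{1,2}$ as $A\to\infty$. Since $|u_A|_\Gamma\le A$ and $\int_U|\nabla\chi_t|^2\to0$ by Lemma~\ref{lem:cutoff}, we also have $\chi_tu_A\to u_A$ as $t\to\infty$.

It remains to approximate a function supported over a compact subset of $U$. A finite partition of unity reduces this to a function supported over an evenly covered ball. We then discard all but finitely many sheets and mollify.
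\end{proof}

The next lemma is the only place where admissibility is used.

\begin{lemma}\label{lem:hardy}
Let $k$ be a smooth function on $\widetilde U$ with $k,\pp k\in L^2$. For every compact set $K\subset Y\setminus E$,
\[
\lim_{t\to\infty}\int_{K\cap U}|k|_\Gamma^2\,|\Delta_\omega\chi_t|\,\omega^n=0 .
\]
\end{lemma}
\begin{proof}
It suffices to work near a point of $F\setminus E$, in the coordinates of Lemma~\ref{lem:metric}(2). Write $d=d_j$ and $m=m_j$, and substitute $z=\zeta^m$. The covering becomes trivial over $\{\zeta\ne0\}$, so $k$ becomes a family of functions $k_\gamma(\zeta,w)$ indexed by $\Gamma$.

The integral of $|\partial_{\bar z}k|^2$ over a slice is conformally invariant. Moreover, since $m(1-d)\le1$,
\[
|z|^{-2d}dA_z=m^2|\zeta|^{2m(1-d)-2}dA_\zeta\ge dA_\zeta\qquad\text{for }|\zeta|<1.
\]
Lemma~\ref{lem:metric}(2) therefore gives
\begin{equation}\label{eq:slices}
\sum_\gamma\iint\big(|k_\gamma|^2+|\partial_{\bar\zeta}k_\gamma|^2\big)dA_\zeta\,dV_w<\infty .
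\end{equation}

Suppose that a function $h$ on a punctured disc has $h,\pp h\in L^2$. Cutting off at radius $\rho$ produces an error in $\pp h$ of $L^1$ norm at most $C\|h\|_{L^2(|\zeta|<\rho)}$, which tends to zero. Thus the distribution $\pp h$ on the whole disc is in $L^2$. The interior estimate for $\pp$ and the two-dimensional Hardy inequality give, on a smaller disc,
\[
\int\frac{|h|^2}{|\zeta|^2\log^2|\zeta|}\,dA_\zeta\le C\big(\|h\|_{L^2}^2+\|\pp h\|^2_{L^2}\big).
\]
Apply this to the slices in \eqref{eq:slices} and sum. It follows that $|k|_\Gamma^2$ is locally integrable for the measure $|z|^{-2}(\log|z|)^{-2}dA_z\,dV_w$.

Here $\lambda-\log|z|^2$ is smooth and $\tr_\omega\kappa$ is bounded. So \eqref{eq:cutoff} gives
\[
|\Delta_\omega\chi_t|\,\omega^n\le C\Big(\frac{dA_z\,dV_w}{|z|^2\log^2|z|}+\omega^n\Big)\mathbf 1_{\{\lambda\le-t\}},
\]
and dominated convergence finishes the proof.
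\end{proof}

\subsection{A logarithmic Kato argument}

\begin{lemma}\label{lem:kato}
Let $f\in C_c^\infty(\widetilde U)$, and let $k$ be a complex-valued solution of $k-\Delta_\omega k=f$ with $k,\pp k\in L^2(\widetilde U)$. Then $\partial k\in L^2(\widetilde U)$.
\end{lemma}
\begin{proof}
By interior elliptic estimates on the sheets over a small ball, $k$ is locally a smooth $\ell^2(\Gamma)$-valued function on $U$. Put
\[
v=|k|_\Gamma^2,\qquad a=|\partial k|_\Gamma,\qquad b=|\pp k|_\Gamma,\qquad e=2|k|_\Gamma|\Delta_\omega k|_\Gamma .
\]
The functions $v$, $b^2$ and $e$ are integrable on $U$. We have
\[
\Delta_\omega v\ge a^2+b^2-e,\qquad |\partial v|^2\le v(a+b)^2 .
\]
The second inequality is the improved Kato inequality that we need. When $b=0$, it makes $\log v$ a subsolution.

For $A\ge1$, set $\Phi=A\log(1+v/A)$ and $q=A/(A+v)$. Since $q^2v/A=q(1-q)$,
\begin{equation}\label{eq:Phi}
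\begin{aligned}
\Delta_\omega\Phi&=q\Delta_\omega v-\frac{q^2}{A}|\partial v|^2
\ge q(a^2+b^2)-q(1-q)(a+b)^2-e\\
&=q^2(a^2+b^2)-2q(1-q)ab-e\ \ge\ \tfrac12q^2a^2-2b^2-e .
\end{aligned}
\end{equation}
We claim that, for fixed $A$,
\begin{equation}\label{eq:noflux}
\lim_{t\to\infty}\int_U\Phi\,|\Delta_\omega\chi_t|\,\omega^n=0 .
\end{equation}
Let $V$ be a closed neighborhood of $E$. Since $\Phi\le v$, the integral over $U\setminus V$ tends to zero by Lemma~\ref{lem:hardy}. On $V$ we use the elementary bound
\[
\Phi\le A\log(1+R)+v/R\qquad(R>0).
\]
Take $R=e^{2Ct}$, where $C$ is the constant in the pointwise estimate of Lemma~\ref{lem:cutoff}. Then
\[
\int_{V\cap U}\Phi|\Delta_\omega\chi_t|\,\omega^n\le C'At\int_{V\cap U}|\Delta_\omega\chi_t|\,\omega^n+e^{-Ct}\int_Uv\,\omega^n .
\]
By Lemma~\ref{lem:cutoff}, the $\limsup$ of the right side is at most $C''A\sigma(V)$, with $C''$ independent of $V$. Shrinking $V$ to $E$ and using $\sigma(E)=0$ proves \eqref{eq:noflux}.

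Now multiply \eqref{eq:Phi} by $\chi_t$, integrate by parts and let $t\to\infty$. We get
\[
\frac12\int_Uq^2a^2\,\omega^n\le\int_U(2b^2+e)\,\omega^n .
\]
The right side does not depend on $A$, and $q$ increases to $1$ as $A\to\infty$.
\end{proof}

\subsection{Approximation by complete metrics}
Following Demailly \cite{Dem82}, we approximate $\omega$ by complete metrics. Let $\widehat\omega$ be a complete K\"ahler metric on $U$, for instance one of Poincar\'e type along $F$. For $\tau>0$, the metric $\omega_\tau=\omega+\tau\widehat\omega$ is complete on $\widetilde U$. A subscript $\tau$ indicates that an object is defined using $\omega_\tau$.

\begin{proof}[Proof of Proposition~\ref{prop:hessian}]
The first assertion is Lemma~\ref{lem:density}. It implies that, for $f\in C_c^\infty(\widetilde U)$, the equation
\begin{equation}\label{eq:resolvent}
h-\Delta_\omega h=f
\end{equation}
has exactly one solution in $W^{1,2}(\widetilde U)$. These solutions form a core for $\Delta$. So it suffices to prove $\|\nabla^2h\|_{L^2}\le C\|f\|_{L^2}$ when $f$, and hence $h$, is real.

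\emph{The mixed derivatives.} Let $h_\tau\in W_0^{1,2}(\widetilde U,\omega_\tau)$ solve $h_\tau-\Delta_{\omega_\tau}h_\tau=f$. The $L^2(\omega_\tau)$ norms of $h_\tau$, $dh_\tau$ and $\Delta_{\omega_\tau}h_\tau$ are at most $C\|f\|_\tau$. For a compactly supported $(0,1)$-form $\beta$, the K\"ahler identities give
\[
\|\partial\beta\|_\tau^2=\|\pp\beta\|_\tau^2+\|\pp^*_\tau\beta\|_\tau^2 .
\]
By completeness, there are exhausting cut-off functions whose gradients tend uniformly to zero. Multiplying $\pp h_\tau$ by these, we obtain $\|\partial\pp h_\tau\|_\tau\le C\|f\|_\tau$.

As $\tau\to0$, a subsequence of $h_\tau$ converges locally smoothly to a solution of \eqref{eq:resolvent}. By Fatou's lemma the limit lies in $W^{1,2}$, so it equals $h$, and
\begin{equation}\label{eq:mixed}
\|\partial\pp h\|_{L^2}\le C\|f\|_{L^2}.
\end{equation}

\emph{The pure derivatives.} We now use the metric $\omega_\tau$ together with the \emph{fixed} measure
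\[
\omega^n=e^{-\phi_\tau}\omega_\tau^n,\qquad\phi_\tau=\log(\omega_\tau^n/\omega^n).
\]
Let $\vartheta_\tau$ be the formal adjoint of $\pp$ for these data. Apply the Riesz representation theorem on the completion of $C_c^\infty$ for the norm $\int(|k|^2+|\pp k|_\tau^2)\omega^n$. This gives a smooth complex-valued solution of
\[
k_\tau+\vartheta_\tau\pp k_\tau=f
\]
such that the integrals of $|k_\tau|^2$, $|\pp k_\tau|_\tau^2$ and $|\vartheta_\tau\pp k_\tau|^2$ against $\omega^n$ are at most $\|f\|_{L^2}^2$.

The curvature term in the weighted Bochner--Kodaira formula is
\[
\Ric(\omega_\tau)+\ddb\phi_\tau=\Ric(\omega)\ge-\omega_\tau .
\]
Thus every compactly supported $(0,1)$-form $\beta$ satisfies
\[
\int|\nabla_\tau^{0,1}\beta|_\tau^2\,\omega^n\le\int\big(|\pp\beta|_\tau^2+|\vartheta_\tau\beta|^2+|\beta|_\tau^2\big)\omega^n .
\]
By completeness again, this extends to $\beta=\pp k_\tau$, and the right side is then at most $2\|f\|_{L^2}^2$.

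As $\tau\to0$, we have $\omega_\tau\to\omega$ and $\phi_\tau\to0$ locally smoothly. So a subsequence of $k_\tau$ converges locally smoothly to a solution $k$ of \eqref{eq:resolvent} with
\[
k,\ \pp k\in L^2,\qquad\|\nabla^{0,1}\pp k\|_{L^2}^2\le2\|f\|_{L^2}^2 .
\]
Lemma~\ref{lem:kato} gives $k\in W^{1,2}$, and hence $k=h$. Since $h$ is real, this estimate and \eqref{eq:mixed} control all components of $\nabla^2h$.
\end{proof}

\section{Heat kernel estimates and packing}\label{sec:heat}

The conclusion of Proposition~\ref{prop:hessian} can take the place of completeness in the argument of Li--Yau \cite{LY}.

\begin{prop}\label{prop:packing}
Let $(M,g)$ be a connected, possibly incomplete, Riemannian $N$-manifold with $\Ric\ge-g$. Suppose that $W^{1,2}(M)=W_0^{1,2}(M)$ and that $\|\nabla^2h\|_{L^2}\le C(\|h\|_{L^2}+\|\Delta h\|_{L^2})$ on the domain of $\Delta$. Then metric balls have finite volume, and every ball of radius $4$ can be covered by $K(N)$ balls of radius $1$.
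\end{prop}

The constant $K(N)$ does not depend on the constant in the Hessian estimate. Let $P_t$ be the heat semigroup of $M$ and $p_t(x,y)$ its kernel. The kernel is positive and symmetric, and $\int p_t(x,\cdot)$ is nonincreasing in $t$ and at most $1$.

\begin{lemma}\label{lem:MP}
Let $w$ be a continuous weak subsolution of the heat equation on $M\times[0,T]$. If $w(\cdot,0)\le0$ and $w_+\in L^2([0,T];W^{1,2})$, then $w\le0$.
\end{lemma}
\begin{proof}
Extend $w_+$ by zero to negative times and mollify in time. The result is a nonnegative weak subsolution $\bar w$ which is smooth in $t$ with values in $W^{1,2}=W_0^{1,2}$, and which vanishes at early times. We may test the inequality against $\bar w$ itself. This gives $\frac{d}{dt}\|\bar w\|_{L^2}^2\le0$, so $\bar w=0$.
\end{proof}

\begin{lemma}\label{lem:LY}
For $y\in M$ and $0<t\le1$, the function $p=p_t(y,\cdot)$ satisfies
\begin{equation}\label{eq:LY}
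\frac{|\nabla p|^2}{p}\le\Big(1+\frac{2t}3\Big)\partial_tp+\frac{2N}{t}\,p .
\end{equation}
\end{lemma}
\begin{proof}
Let $0\le f\in C_c^\infty(M)$ and $u=P_tf$. Then $u$ is smooth up to $t=0$. The functions $u$ and $\Delta u=P_t\Delta f$ are bounded in $W^{1,2}$, and by hypothesis $\nabla^2u$ is bounded in $L^2$. By Bochner's formula and Kato's inequality, $e^{-t}|\nabla u|-\sup|\nabla f|$ is a weak subsolution. Lemma~\ref{lem:MP} shows that $|\nabla u|\le e^t\sup|\nabla f|$.

For $\epsilon>0$, put $u_\epsilon=u+\epsilon$, $\psi=\log u_\epsilon$ and $I=u_\epsilon|\nabla\psi|^2$. We linearize Bochner's inequality as in \cite{BQ}. We have
\[
(\partial_t-\Delta)I=-2u_\epsilon\big(|\nabla^2\psi|^2+\Ric(\nabla\psi,\nabla\psi)\big)\le-\frac2Nu_\epsilon(\Delta\psi)^2+2I .
\]
Insert $(\Delta\psi)^2\ge2\gamma\Delta\psi-\gamma^2$ with $\gamma=-\frac N2(1+\frac1t)$, and use $u_\epsilon\Delta\psi=\Delta u-I$. This gives
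\[
(\partial_t-\Delta)(t^2I)\le(2t+2t^2)\Delta u+\frac N2(1+t)^2u_\epsilon .
\]
Consequently
\[
Q:=t^2I-\Big(t^2+\frac{2t^3}3\Big)\Delta u-\frac N2\Big(t+t^2+\frac{t^3}3\Big)u_\epsilon
\]
is a subsolution which vanishes at $t=0$. Since $|\nabla u|$ is bounded, $I$ is bounded in $W^{1,2}$ for $t\le1$. Thus $Q$ is a function bounded in $W^{1,2}$ minus a nonnegative function of $t$, and Lemma~\ref{lem:MP} gives $Q\le0$. Let $\epsilon\to0$, and then let $f$ converge to the Dirac mass at $y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:packing}]
Integrating \eqref{eq:LY} along paths in $M$ gives, for $0<s\le\frac12$,
\begin{equation}\label{eq:harnack}
p_s(y,z)\le C(N,s)\,e^{d(x,y)^2}\,p_1(x,z).
\end{equation}
Taking $z=y$, we see that $p_1(\cdot,y)$ has a positive lower bound on each ball about $y$. Its integral is at most $1$, so balls have finite volume.

Fix $y$, write $p_t=p_t(y,\cdot)$, and let $t<1$. By \eqref{eq:LY}, $t^{2N}p_t$ is nondecreasing. Hence $(p_{t+h}-p_t)/h\ge-2Np_t/t$ for small $h>0$. Since the total mass is nonincreasing, Fatou's lemma gives $\int\partial_tp_t\le0$. Integrating \eqref{eq:LY}, we conclude that
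\[
\int_M\frac{|\nabla p_t|^2}{p_t}\le\frac{2N}t .
\]
The function $f=(1-2d(y,\cdot))_+$ lies in $W^{1,2}=W^{1,2}_0$, so
\[
\Big|\frac d{dt}\int fp_t\Big|=\Big|\int\langle\nabla f,\nabla p_t\rangle\Big|\le2\sqrt{2N/t}.
\]
Also $\int fp_t\to f(y)=1$ as $t\to0$. With $s=1/(128N)$, it follows that
\[
\int_{B(y,1/2)}p_s(y,\cdot)\ge\frac12 .
\]

Now let $y_1,\dots,y_K\in B(x,4)$ have mutual distances at least $1$. The balls $B(y_i,\frac12)$ are disjoint, so \eqref{eq:harnack} gives
\[
1\ge\sum_i\int_{B(y_i,1/2)}p_1(x,\cdot)\ge c(N)\sum_i\int_{B(y_i,1/2)}p_s(y_i,\cdot)\ge\frac{c(N)K}2 .
\]
A maximal such family provides the covering.
\end{proof}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:AB}

\subsection{Virtual nilpotency}

\begin{prop}\label{prop:margulis}
There is $\epsilon_n>0$ with the following property. Let $(X,D,\omega)$ be as in Section~\ref{sec:KE}, and let $\Gamma$ be the group of an admissible covering of $U$. If $\Gamma$ is generated by loops in $U$ with a common base point and of length less than $\epsilon_n$, then $\Gamma$ is virtually nilpotent.
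\end{prop}
\begin{proof}
By Proposition~\ref{prop:hessian}, Proposition~\ref{prop:packing} applies to $\widetilde U$ with $N=2n$. The translates of a sufficiently small ball in $\widetilde U$ are disjoint, and bounded sets have finite volume. So $\Gamma$ satisfies the discreteness hypothesis of Theorem~\ref{thm:BGT}, and we may take $\epsilon_n=\epsilon(K(2n))$.
\end{proof}

The next proof follows the strategy of \cite{DPS,Pau97,Liu}: the curvature is made almost nonnegative while the K\"ahler class is kept fixed, up to scaling.

\begin{prop}\label{prop:nilpotent}
The groups in Theorems~\ref{thm:A} and~\ref{thm:B} are finitely generated and virtually nilpotent.
\end{prop}
\begin{proof}
Both groups are quotients of the fundamental group of the complement of a normal crossing divisor in a compact manifold, so they are finitely generated.

In the setting of Theorem~\ref{thm:B}, we may pass to a quasi-\'etale cover with trivial canonical sheaf \cite{BGL}. Scaling down the Ricci-flat metric makes any finite set of loops short. Proposition~\ref{prop:margulis} then applies to the universal cover of $X_{\reg}$.

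Now let $(X,D)$ be as in Theorem~\ref{thm:A}. Put $\Gamma=\pi_1(X,D)$ and $V=X_{\reg}\setminus\supp D$. Fix a very ample divisor $L$ and a Fubini--Study form $\omega_L$ in its class. For rational $\epsilon>0$, the divisor $-(K_X+D)+\epsilon L$ is ample. By Bertini's theorem there is an effective $\Q$-divisor $G_\epsilon\sim_\Q-(K_X+D)+\epsilon L$ which has no component in common with $D$ and such that $(X,D+G_\epsilon)$ is klt. We have $K_X+D+G_\epsilon\sim_\Q\epsilon L$, so this pair is in setting (I). Its K\"ahler--Einstein metric $\omega_\epsilon$ on $U_\epsilon=V\setminus\supp G_\epsilon$ satisfies
\begin{equation}\label{eq:mass}
\int_{U_\epsilon}\omega_\epsilon\wedge\omega_L^{n-1}\le C\epsilon .
\end{equation}
The surjection $\pi_1(U_\epsilon)\to\pi_1(V)\to\Gamma$ kills the meridians of $G_\epsilon$. It therefore defines an admissible covering of $U_\epsilon$.

It remains to find short generators. Choose loops $c_1,\dots,c_l$ at $x_0\in V$ which generate $\pi_1(V)$. By isotopy extension, there are compactly supported isotopies $(\phi^a_s)_{s\in[0,1]}$ of $V$, starting at the identity, such that $s\mapsto\phi_s^a(x_0)$ represents $c_a$. Each $\phi_1^a$ fixes $x_0$ and preserves orientation, so we may arrange that it is the identity on a ball $B$ about $x_0$. These choices do not depend on $\epsilon$.

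For every $x\in B$, the loops $c_{a,x}(s)=\phi_s^a(x)$ generate $\pi_1(V,x)$. The map $(s,x)\mapsto\phi^a_s(x)$ is a submersion and $\supp G_\epsilon$ has real codimension two. Hence, for almost every $x$, these loops lie in $U_\epsilon$. By a change of variables, the Cauchy--Schwarz inequality and \eqref{eq:mass},
\[
\int_B\sum_a\operatorname{length}_{\omega_\epsilon}(c_{a,x})\,\omega_L^n(x)\le C\int_{U_\epsilon}(\tr_{\omega_L}\omega_\epsilon)^{1/2}\omega_L^n\le C\sqrt\epsilon .
\]
For small $\epsilon$, there is therefore a point $x$ at which all these loops lie in $U_\epsilon$ and are shorter than $\epsilon_n$. Proposition~\ref{prop:margulis} applies.
\end{proof}

\subsection{From nilpotent to abelian}
The following is a version for the regular locus of an argument of Campana \cite{Cam95}.

\begin{lemma}\label{lem:albanese}
Let $X$ be a compact K\"ahler space with rational singularities whose Albanese map $X\to T$ is surjective. Then every torsion-free nilpotent quotient $\Lambda$ of $\pi_1(X_{\reg})$ is abelian of rank at most $2\dim T$.
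\end{lemma}
\begin{proof}
Let $\pi\colon Y\to X$ be a projective resolution with $Y\setminus\bigcup E_i=X_{\reg}$, where the $E_i$ are the exceptional prime divisors. Since the singularities are rational, the composition $\alpha\colon Y\to T$ is the Albanese map of $Y$. Consider the exact sequence with rational coefficients
\[
0\to H^1(Y)\to H^1(X_{\reg})\to\bigoplus_i\Q[E_i]\to H^2(Y)\to H^2(X_{\reg}).
\]
By the negativity lemma \cite[Lemma~3.39]{KM}, no nonzero combination of the $E_i$ has degree zero on all $\pi$-contracted curves. Classes in $\alpha^*H^2(T)$ do have degree zero on those curves. Moreover, $\alpha^*$ is injective because $Y$ is K\"ahler and $\alpha$ is surjective. Hence $H^1(X_{\reg})=H^1(T)$, and $H^2(T)$ injects into $H^2(X_{\reg})$.

It follows that the cup product $\bigwedge^2H^1(X_{\reg})\to H^2(X_{\reg})$ is injective. Since $H^1(\Lambda)\subset H^1(X_{\reg})$, the cup product $\bigwedge^2H^1(\Lambda)\to H^2(\Lambda)$ is injective too. Its kernel is dual to $(\Lambda_2/\Lambda_3)\otimes\Q$, where $\Lambda_i$ is the lower central series. So the Malcev Lie algebra of $\Lambda$ is abelian, and therefore so is $\Lambda$. Its rank is at most $b_1(X_{\reg})=2\dim T$.
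\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Proposition~\ref{prop:nilpotent}, $\pi_1(X,D)$ has a torsion-free nilpotent normal subgroup $\Lambda$ of finite index. The corresponding cover $V'$ of $X_{\reg}\setminus\supp D$ extends to a finite morphism $f\colon X'\to X$ with $X'$ normal and projective.

Write $K_{X'}+D'=f^*(K_X+D)$. Along a divisor over $D_j$ the ramification index $e$ divides $m_j$, so the coefficient of $D'$ there is $1-e(1-d_j)\ge0$. Thus $(X',D')$ is a klt pair \cite[Proposition~5.20]{KM}, and $-(K_{X'}+D')$ is nef. In particular $X'$ has rational singularities. By Q.~Zhang's theorem \cite{Zha}, the Albanese map of a projective log canonical pair with nef anti-log-canonical divisor is dominant. This applies to $(X',D')$.

The meridians of the divisors in $X'_{\reg}\setminus V'$ have finite order in $\pi_1(X,D)$, so they are trivial in $\Lambda$. Therefore $\Lambda$ is a quotient of $\pi_1(X'_{\reg})$, and Lemma~\ref{lem:albanese} completes the proof.
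\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Proposition~\ref{prop:nilpotent}, there is a quasi-\'etale cover $X'\to X$ such that $\pi_1(X'_{\reg})$ is torsion-free and nilpotent. By the decomposition theorem \cite[Theorem~A]{BGL}, we may pass to a further cover and assume
\[
X'=T\times\prod_iX_i,
\]
where $T$ is a torus and each $X_i$ is irreducible Calabi--Yau or irreducible holomorphic symplectic. The factors have rational singularities and irregularity zero, so the Albanese map of $X'$ is the projection to $T$.

Each $\pi_1((X_i)_{\reg})$ is a torsion-free nilpotent group, and Lemma~\ref{lem:albanese} applied to $X_i$ shows that it is trivial. Hence $\pi_1(X'_{\reg})=\pi_1(T)$. This proves both assertions, since $T$ is a point when $\tilde q(X)=0$.
\end{proof}

\section{Local fundamental groups of Ricci-bounded limits}\label{sec:C}

\subsection{Setup}
By rescaling and volume comparison, it suffices to prove Theorem~\ref{thm:C} for $r=1$. In this section, $c$ and $C$ are positive constants depending only on $N$ and $v$. We use the following facts from \cite{And1,ChC1,ChC2,CN}.
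\begin{enumerate}[label=(Z\arabic*),leftmargin=*]
\item The set $\cR$ is an open manifold. In harmonic coordinates its metric is in $W^{2,q}_{\rm loc}$ for every $q<\infty$, and $|\Ric|\le N-1$ almost everywhere. The distance of $Z$ restricts to the length metric on $\cR$.
\item For every $a<4$, the $s$-neighborhood of $Z\setminus\cR$ meets $B(z,1)$ in a set of volume $O(s^a)$. Thus there are Lipschitz functions $0\le\chi_j\le1$ which vanish near $Z\setminus\cR$, converge to $1$ on $\cR$, and satisfy $\int_{B(z,1)}|\nabla\chi_j|^a\to0$ for every $a<4$.
\item There is $x_0\in B(z,\frac1{100})$ such that $B(x_0,\rho)$, with $\rho=\rho(N,v)$, lies in a harmonic coordinate ball in $B(z,\frac12)\cap\cR$ with uniform bounds on the metric.
\item The Sobolev inequality holds on $B(z,1)$. There is a function $0\le\phi\le1$ which is supported in $B(z,\frac34)$, equals $1$ on $B(z,\frac12)$, and satisfies $|\nabla\phi|+|\Delta\phi|\le C$.
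\end{enumerate}

Let $\Omega$ be the component of $B(z,1)\cap\cR$ containing $x_0$. Let $\widetilde\Omega$ be its universal cover and $\Gamma$ the deck group. Fix a lift $\tilde x_0$, and a function $0\le f\le1$ with $|\nabla f|\le C$ which is supported in $B(\tilde x_0,\rho/2)$ and equals $1$ on $B(\tilde x_0,\rho/4)$. Put
\[
u=(1-\Delta)^{-1}f\in W^{1,2}_0(\widetilde\Omega).
\]
Then $u>0$. The translates of $f$ have disjoint supports and the resolvent is Markovian, so
\begin{equation}\label{eq:sum}
\sum_{\gamma\in\Gamma}u\circ\gamma\le1 .
\end{equation}
Comparison with the Dirichlet problem in the chart of (Z3), together with interior estimates, gives
\begin{equation}\label{eq:source}
u\ge c,\qquad|\nabla u|\le C\qquad\text{on }B(\tilde x_0,\rho/2).
\end{equation}
By (Z1), $u\in W^{3,q}_{\rm loc}$. Interior estimates on the sheets show that $|\nabla u|_\Gamma^2\in W^{2,q}_{\rm loc}(\Omega)$. The computations below hold almost everywhere, and therefore weakly.

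\subsection{Local boundedness}
The following is the argument of \cite[Section~3.4]{HZ}, in elliptic form and with coefficients in $\ell^2(\Gamma)$.

\begin{lemma}\label{lem:bounded}
The function $|\nabla u|_\Gamma$ is bounded on $\Omega\cap B(z,\frac34)$.
\end{lemma}
\begin{proof}
Put $w=(1+|\nabla u|_\Gamma^2)^{1/2}\in L^2(\Omega)$. Bochner's formula and $\Delta u=u-f$ give
\[
w\Delta w+|\nabla w|^2\ge|\nabla^2u|_\Gamma^2-Cw^2 .
\]
The operator norm of a symmetric $N\times N$ matrix $S$ is at most $\sqrt{1-1/N}\,|S|+|\tr S|/N$. Apply this on each sheet, and note that $|\Delta u|_\Gamma\le2$ by \eqref{eq:sum}. We obtain the improved Kato inequality
\[
|\nabla w|^2\le\Big(1-\frac1{2N}\Big)|\nabla^2u|_\Gamma^2+C .
\]
Hence $w\Delta w\ge\frac1{2N}|\nabla w|^2-Cw^2$. With $\beta=1-\frac1{4N}$ and $y=w^{\beta/2}$, this becomes
\begin{equation}\label{eq:y}
\Delta y^2\ge c|\nabla y|^2-Cy^2 .
\end{equation}
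Since $4/(2-\beta)<4$, H\"older's inequality and (Z2) give
\begin{equation}\label{eq:yerror}
\int_\Omega y^2|\nabla\chi_j|^2\le\|w\|_{L^2}^\beta\Big(\int_\Omega|\nabla\chi_j|^{4/(2-\beta)}\Big)^{1-\beta/2}\longrightarrow0 .
\end{equation}

Let $y_L=\min\{y,L\}$, let $k\ge0$, and let $\eta$ be Lipschitz with compact support in $\Omega$. Testing \eqref{eq:y} against $\eta^2y_L^{2k}$ yields
\[
\int\eta^2y_L^{2k}|\nabla y|^2\le C\int(\eta^2+|\nabla\eta|^2)y^2y_L^{2k},
\]
and therefore
\[
\int|\nabla(\eta\,y\,y_L^k)|^2\le C(k+1)^2\int(\eta^2+|\nabla\eta|^2)y^2y_L^{2k}.
\]
Take $\eta=\zeta\chi_j$, where $\zeta$ is a Lipschitz cut-off function supported in $B(z,1)$, and apply the Sobolev inequality. For fixed $L$, the terms containing $\nabla\chi_j$ tend to zero by \eqref{eq:yerror}. Letting $j\to\infty$ and then $L\to\infty$, we obtain the usual inequalities of Moser iteration, with cut-off functions that are allowed to meet the singular set. The iteration starts from $y\in L^2$ and bounds $y$ on $\Omega\cap B(z,\frac34)$.
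\end{proof}

\subsection{The gradient estimate and short loops}
We can now prove an estimate of Cheng--Yau type \cite{CY} on the cover.

\begin{lemma}\label{lem:CY}
We have $|\nabla\log u|\le C$ on the preimage of $\Omega\cap B(z,\frac12)$.
\end{lemma}
\begin{proof}
For $\epsilon>0$ and a constant $A\ge2$, put
\[
u_\epsilon=u+\epsilon,\qquad\psi=\log u_\epsilon,\qquad I=u_\epsilon|\nabla\psi|^2,\qquad P=\phi^4I-Au_\epsilon .
\]
We work on the open set $\{P>0\}$. If $A$ is large, \eqref{eq:source} shows that this set avoids $\supp f$, so that $\Delta u=u$ on it. Write $H=|\nabla^2\psi|$. Bochner's formula gives
\[
\Delta I=2u_\epsilon\big(H^2+\Ric(\nabla\psi,\nabla\psi)\big)+2I-u|\nabla\psi|^2\ge2u_\epsilon H^2-CI .
\]
Since $\Delta\psi=u/u_\epsilon-|\nabla\psi|^2$ and $|\nabla\psi|^2>A\ge2$, we have $|\nabla\psi|^2\le2\sqrt NH$. It follows that $|\nabla I|\le Cu_\epsilon H|\nabla\psi|$. Put $b=\phi^2|\nabla\psi|^2$, so that $b>A$. Then
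\begin{align*}
\Delta P&\ge u_\epsilon\big(2\phi^4H^2-C\phi^3H|\nabla\psi|-Cb-A\big)\\
&\ge u_\epsilon\big(\phi^4H^2-Cb\big)\ge u_\epsilon\Big(\frac{b^2}{4N}-Cb\Big).
\end{align*}
Fix $A=A(N,v)$ so large that the last expression is at least $u_\epsilon b$. As $u_\epsilon b\ge P$, we obtain $\Delta P_+\ge P_+$ weakly on $\widetilde\Omega$.

We have $P\le\phi^4|\nabla u|^2/\epsilon-A\epsilon$. Thus
\[
\overline P:=\sum_\gamma P_+\circ\gamma
\]
is locally a finite sum. It defines a function on $\Omega$ which vanishes outside $\supp\phi$ and is bounded by Lemma~\ref{lem:bounded}. Testing $\Delta\overline P\ge\overline P$ against $\chi_j^2\overline P$ gives
\[
\int_\Omega\chi_j^2\overline P^2\le\int_\Omega|\nabla\chi_j|^2\overline P^2\longrightarrow0 .
\]
Hence $P\le0$, which says that $\phi^4|\nabla\log(u+\epsilon)|^2\le A$. Let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
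Let $\tilde d$ be the length metric of $\widetilde\Omega$. If $\tilde d(\tilde x_0,\gamma\tilde x_0)\le\frac14$, the two points are joined by a path of length less than $\frac13$, and this path lies over $B(z,\frac12)$. By \eqref{eq:source} and Lemma~\ref{lem:CY}, $u(\gamma\tilde x_0)\ge c$. By \eqref{eq:sum}, there is therefore an integer $C_0=C_0(N,v)$ such that
\begin{equation}\label{eq:count}
\#\{\gamma\in\Gamma:\tilde d(\tilde x_0,\gamma\tilde x_0)\le\tfrac14\}\le C_0 .
\end{equation}

We conclude with Anderson's short loop argument \cite{And2}. Set $\delta=1/(100C_0)$ and let $x\in B(z,\delta)\cap\cR$. By (Z1), $x$ lies in $\Omega$ and has a lift $\tilde x$ with $\tilde d(\tilde x,\tilde x_0)<\frac1{40}$. Put
\[
S=\{\gamma\in\Gamma:\tilde d(\tilde x,\gamma\tilde x)\le5\delta\}.
\]
Subdivide a loop in $B(z,\delta)\cap\cR$ based at $x$ into arcs of length at most $\delta$. Join the subdivision points to $x$ by paths in $\cR$ of length less than $2\delta$; these paths lie in $\Omega$. This shows that the image in the theorem is contained in the group generated by $S$.

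Every element of $S^{C_0}$ moves $\tilde x$ by at most $\frac1{20}$, and so moves $\tilde x_0$ by at most $\frac1{10}$. By \eqref{eq:count}, $\#S^{C_0}\le C_0$. The chain $\{1\}\subset S\subset S^2\subset\cdots$ increases strictly until it equals the group generated by $S$. That group is therefore $S^{C_0}$, and it has order at most $C_0$.
\end{proof}

\end{document}
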